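\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\GG}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\mf}{\mathfrak}
\newcommand{\mbf}{\mathbf}
\newcommand{\Pois}{\operatorname{Pois}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\dd}{\,\mathrm d}

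\title{The number of integers represented by a binary quadratic form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N_f(x)$ be the number of positive integers up to $x$ represented by a primitive positive definite binary quadratic form $f$ of discriminant $-D$. We prove an asymptotic formula for $N_f(x)$ which holds uniformly for all $D=o(x)$. It has two Gaussian transitions, near $D=(\log x)^{\log 2}$ and $D=(\log x)^{2\log 2}$. Between them it involves a non-constant periodic function of $\log_2H$, where $H$ is the number of classes in a genus. In particular, we prove the conjecture of Blomer and Granville on the order of magnitude of $N_f(x)$.

The formula comes from a compound Poisson law for the number of representations. For fundamental discriminants, this law also gives asymptotics for all moments of the representation function, with the same uniformity.
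\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\part{Introduction and setup}

\section{Introduction}

\subsection{Main result and history}
Let $f$ be a primitive positive definite integral binary quadratic form of discriminant $-D$, and let $N_f(x)$ count the positive integers $n\le x$ which it represents. The classical theorem of Landau \cite{Landau} and Bernays \cite{Bernays} states that $N_f(x)\sim b_Dx/\sqrt{\log x}$ when $f$ is fixed. If instead $D$ is large compared with $\log x$, then few integers are represented many times, and $N_f(x)$ is comparable to the area of the ellipse $f\le x$. Our aim is an asymptotic formula covering these two situations and everything between them.

Write $h$ for the class number, $g$ for the number of genera and $\chi=(\frac{-D}{\cdot})$ for the Kronecker symbol. Following Blomer and Granville \cite{BG}, we measure the size of the class group against $x$ by setting
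\begin{equation}\label{params}
H:=\frac hg,\quad L:=L(1,\chi),\quad \ell:=\frac{\varphi(D)}{D}L,\quad T:=\max\big(1,\log(\ell\log x)\big),\quad \kappa:=\frac{\log_2H}{T}.
\end{equation}
Here $\log_2$ is the logarithm to base $2$. If $\kappa$ is bounded then $T\sim\log\log x$ and $D=(\log x)^{2\kappa\log2+o(1)}$. Let $u$ be the least value of $a/\gcd(a,b)$ over all forms $aX^2+bXY+cY^2$ equivalent to $f$. Thus $u=1$ exactly when the class of $f$ is ambiguous.

\begin{theorem}\label{main}
The following hold uniformly in $f$ as $x/D\to\infty$.
\begin{enumerate}
\item[\textup{(i)}] If $\kappa\le\frac12+T^{-1/4}$, then
\[N_f(x)\sim B_f(0)\,\frac{Lx}{g}\,e^{-T/2}\;\PP\big(\Pois(T/2)>\log_2H\big).\]
\item[\textup{(ii)}] If $\frac12+T^{-1/4}\le\kappa\le1-T^{-1/4}$, then
\[N_f(x)\sim\Psi_f(\kappa,\log_2H)\,\frac{Lx}{g}\,\frac{e^{(\kappa-1-\kappa\log2\kappa)T}}{\sqrt{2\pi\kappa T}}.\]
\item[\textup{(iii)}] If $\kappa\ge1-T^{-1/4}$, then
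\[N_f(x)\sim\Big(1-\frac1{2u}\Big)\frac{\pi x}{\sqrt D}\;\PP\big(\Pois(T)\le\log_2H\big).\]
\end{enumerate}
The functions $B_f$ and $\Psi_f$ are given explicitly in \eqref{Psi-def} below. For each $\kappa\in(\frac12,1)$, the function $\xi\mapsto\Psi_f(\kappa,\xi)$ is positive, real-analytic, $1$-periodic and not constant.
\end{theorem}

The question of uniformity in $D$ was taken up by Blomer \cite{Blomer1,Blomer2}, who estimated $N_f(x)$ up to factors $(\log x)^{\eps}$ in his work on sums of two squareful numbers. Blomer and Granville \cite{BG} then conjectured the exact order of magnitude of $N_f(x)$ for fundamental discriminants. They proved their conjecture outside an intermediate range of $\kappa$ which contains $(\frac12,1)$. They also obtained an asymptotic formula once $D$ exceeds a suitable power of $\log x$, and Toma \cite{Toma} extended this to non-fundamental discriminants. In the range $D\le(\log x)^{\log2-\eps}$, Bourgain and Fuchs \cite{BF} showed that almost every squarefree integer represented by the genus of $f$ is represented by $f$.

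Theorem \ref{main} contains the conjecture of Blomer and Granville.

\begin{corollary}\label{bg}
If $-D$ is fundamental and $x/D$ is sufficiently large, then
\[N_f(x)\asymp\begin{cases}
\dfrac{Lx}{g}(\ell\log x)^{-1/2}&\text{if }\kappa\le\frac12,\\[8pt]
\dfrac{Lx}{g}\,\dfrac{(\ell\log x)^{\kappa-1-\kappa\log2\kappa}}{1+(\kappa-\frac12)(1-\kappa)\sqrt{\log\log x}}&\text{if }\frac12<\kappa<1,\\[10pt]
x/\sqrt D&\text{if }\kappa\ge1.\end{cases}\]
\end{corollary}

Three comments on Theorem \ref{main} are in order.
\begin{enumerate}
\item The theorem is unconditional, and $-D$ need not be fundamental. The rate of convergence is ineffective, since we use Siegel's theorem.
\item Let $\Phi$ be the Gaussian distribution function. When $T\to\infty$, the probabilities in (i) and (iii) are $\Phi((\frac12-\kappa)\sqrt{2T})+o(1)$ and $\Phi((\kappa-1)\sqrt T)+o(1)$. Without the probability, (i) is Bernays's formula. That formula therefore remains valid as long as $(\frac12-\kappa)\sqrt T\to\infty$, and fails when this quantity is bounded.
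\item The periodic factor appears because the number of prime factors of $n$ is an integer. Factors of the same kind occur in the theorem of Green and Sawhney \cite{GS} on permutations fixing a $k$-set, and in a conjecture of Granville, Sabuncu and Sedunova \cite{GSS} on integers $a^2+p^2$. In our problem the phase depends on the class number and not on $x$.
\end{enumerate}

\subsection{The functions $B_f$ and $\Psi_f$}\label{defs}
Let $\OO$ be the quadratic order of discriminant $-D$. All ideals in this paper are invertible. Let $G$ be the class group of $\OO$ and $C\in G$ the class of $f$. The genera are the cosets of $G^2$. Write $r_f(n)$ for the number of integral ideals of norm $n$ in $C$, which is the number of representations of $n$ by $f$ up to proper automorphisms.

The \emph{height} $\hgt(\mf w)$ of a fractional ideal $\mf w$ is the least positive integer $t$ with $t\mf w\subset\OO$. We will see in Lemma \ref{reflection} that $u$ is the least height of an ideal of norm $1$ in the class $C^2$. Fix an ideal $\mf w_f$ attaining this height, and define a norm-preserving involution on fractional ideals by
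\[\mf a^*:=\mf w_f\,\overline{\mf a}.\]
For a genus $\GG$, let $\rho_\GG(n)$ be the number of integral ideals $\mf a$ of norm $n$ in $\GG$, and let $\theta_\GG(n)$ be the proportion of these for which $\mf a^*$ is integral. Put $\rho:=\sum_\GG\rho_\GG$.

Given $s\in\mathbb C$, we always write $z=z_s:=2^{s-1}$. Define
\[E(s):=\prod_{\chi(p)=-1}\Big(1-\frac1{p^2}\Big)^{z-1}\prod_{\chi(p)=1}\Big(1-\frac1p\Big)^{2z}\Big(1+1_{p\nmid u}\sum_{v\ge1}\frac{(v+1)^s}{p^v}\Big).\]
For a bounded function $a$ of $\theta\in[0,1]$, set
\begin{equation}\label{B-def}
B(s;a):=\frac{\varphi(D)}D\,\frac{E(s)}{\Gamma(z)}\sum_{m\mid(uD)^\infty}\frac1m\sum_\GG\rho_\GG(m)^s\,a(\theta_\GG(m)).
\end{equation}
Terms with $\rho_\GG(m)=0$ are omitted, here and below. With $s_j:=\log_2(2\kappa)+2\pi ij/\log2$, the functions in Theorem \ref{main} are
\begin{equation}\label{Psi-def}
B_f(s):=B\big(s;(1-\theta/2)^s\big),\qquad \Psi_f(\kappa,\xi):=-\frac1{\log2}\sum_{j\in\Z}\Gamma(-s_j)B_f(s_j)e^{-2\pi ij\xi}.
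\end{equation}
For example, if $-D$ is fundamental and $f$ is the principal form, then $B_f(s)=2^{-s}E(s)/\Gamma(z)$.

\subsection{The Poisson law and the moments of $r_f$}
For $\lambda>0$ and $\theta\in[0,1]$, consider the sum of independent variables
\[\mbf Z(\lambda,\theta):=\Pois\big((1-\theta)\lambda\big)+2\Pois(\theta\lambda/2).\]
This is our model for $r_f(n)$. For a function $F:\Z_{\ge0}\to\R$ with $F(0)=0$, put
\[S(F):=\frac1g\sum_{n\le x}\sum_\GG\E F\big(\mbf Z(\rho_\GG(n)/H,\theta_\GG(n))\big).\]
Write $S_\beta$ for $S(F)$ when $F(j)=j^\beta$. We use the convention $0^0=0$, so that $N_f(x)=\sum_{n\le x}r_f(n)^0$.

\begin{theorem}\label{poisson}
Fix $A\ge1$ and $\beta\ge0$. Fix $F$ such that $F(0)=0$ and $F(j)/j^\beta$ has a finite limit as $j\to\infty$. Suppose that $D\le(\log x)^A$, and that $-D$ is fundamental if $\beta>0$. Then, uniformly in $f$ as $x\to\infty$,
\[\sum_{n\le x}F(r_f(n))=S(F)+o(S_\beta).\]
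\end{theorem}

The moments of $r_f$ are the main subject of \cite{BG}. We obtain asymptotics for all of them. We leave out $\beta=1$, which is just a lattice point count.

\begin{theorem}\label{moments}
Fix $\beta>0$, and suppose that $-D$ is fundamental. Put
\[K(s):=H^{-s}e^{(z_s-1)T},\qquad c_\beta:=1+(2^{\beta-1}-1)/u.\]
The following hold uniformly in $f$ as $x/D\to\infty$. If $\beta>1$ then
\begin{equation}\label{high}
\sum_{n\le x}r_f(n)^\beta\sim\frac{Lx}g\big(c_\beta K(1)+B(\beta;1)K(\beta)\big).
\end{equation}
If $\beta<1$ then, with the positive periodic function $\Psi_{f,\beta}$ of \eqref{Psi-beta},
\begin{equation}\label{low}
\sum_{n\le x}r_f(n)^\beta\sim\frac{Lx}g\times\begin{cases}
B(\beta;1)K(\beta)\,\PP(\Pois(z_\beta T)>\kappa T)&\text{if }\kappa\le z_\beta+T^{-1/4},\\[2pt]
c_\beta K(1)\,\PP(\Pois(T)\le\kappa T)&\text{if }\kappa\ge1-T^{-1/4},\\[2pt]
\Psi_{f,\beta}(\kappa,\log_2H)\,K(\log_22\kappa)/\sqrt{2\pi\kappa T}&\text{otherwise.}\end{cases}
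\end{equation}
\end{theorem}

Theorem \ref{main} is the assertion that \eqref{low} holds with $\beta=0$ for every discriminant. We prove the two results together.

\subsection{Notation}
We write $\LL:=\log x$, and $\tau$ for the divisor function. Random variables are in bold, except that $\Pois(\lambda)$ denotes a Poisson variable of mean $\lambda$. Implied constants and $o(1)$ terms may depend on $A$, $\beta$ and $F$, but never on $f$. We put
\[\psi(\lambda):=\lambda\quad(0\le\lambda\le1),\qquad\psi(\lambda):=\lambda^\beta\quad(\lambda\ge1),\]
so that $\E\mbf Z(\lambda,\theta)^\beta\asymp\psi(\lambda)$ uniformly in $\lambda$ and $\theta$.

\section{Heuristic explanation}

We begin with Blomer's explanation of the three ranges, recorded in \cite{BF}. A product $n$ of $k$ split primes is the norm of $2^k$ ideals, all in one genus. The number of such $n\le x$ belonging to the genus of $f$ is roughly
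\[\frac{Lx}g\,e^{-T}\frac{(T/2)^k}{k!}.\]
A genus has $H$ classes, so $n$ should be represented by $f$ with probability about $\min(1,2^k/H)$. The resulting sum over $k$ is dominated by $k\approx T/2$ when $\kappa<\frac12$, and by $k\approx T$ when $\kappa>1$. In between it is dominated by $k=\log_2H+O(1)$. An asymptotic formula in that range therefore needs the exact probability when $\lambda=2^k/H\asymp1$.

The classes of the $2^k$ ideals are, up to translation, the subset sums of $k$ nearly random elements of $G^2$. This suggests that $r_f(n)$ behaves like $\Pois(\lambda)$. There is one correction. The involution $\mf a\mapsto\mf a^*$ preserves $C$, so a proportion $\theta$ of the ideals fall into $C$ in pairs. This leads to $\mbf Z(\lambda,\theta)$, and to the probability $1-e^{-(1-\theta/2)\lambda}$. Summing over $k$ gives a periodic function of $\log_2H$.

Primes can only be shown to be equidistributed in $G$ once they exceed some $y=\exp(\LL^{o(1)})$, so the small prime factors of $n$ need a different argument. In Section \ref{norm-one} we show, by counting lattice points, that they rarely satisfy any relation in $G$ apart from the one given by $*$. The large prime factors are handled by a general result on subset sums, proved in Section \ref{subset}. In Sections \ref{means} and \ref{model} we evaluate $S_\beta$. Theorem \ref{poisson} is proved in Section \ref{compare}, and the remaining results in Section \ref{final}.

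\section{Ideals of norm one}\label{norm-one}

\subsection{Standard facts}
For the correspondence between forms and ideals, and for genus theory, see \cite{Cox}. We have $|G[2]|=g\ll_\eps D^\eps$. The class number formula reads $h=w\sqrt DL/2\pi$, where $w=|\OO^\times|$ equals $2$ for $D>4$. By Siegel's theorem, $D^{-\eps}\ll_\eps\ell\le L\ll\log D$.

If $(m,n)=1$, an integral ideal of norm $mn$ is uniquely a product of integral ideals of norms $m$ and $n$. If $(n,D)=1$, or if $-D$ is fundamental, then $\rho(n)=\sum_{d\mid n}\chi(d)$ and all ideals of norm $n$ lie in one genus. For all discriminants we have
\begin{equation}\label{rho-bounds}
\rho(p^v)\ll p^{\lfloor v/2\rfloor},\qquad r_f(n)\le3\tau(n),\qquad\rho_\GG(n)\le3H\tau(n).
\end{equation}
The first bound holds because a primitive ideal of norm $p^j$ is determined by a square root of $-D$ modulo $4p^j$, and there are $O(p^{\lfloor j/2\rfloor})$ of these. The other two hold because extension to the maximal order preserves norms and is at most $3$-to-$1$ on each class.

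\subsection{Reflections}
Let $\mathcal U$ be the group of fractional ideals of norm $1$. Its elements in the class $C^2$ correspond to rational reflections of the lattice of $f$.

\begin{lemma}\label{reflection}
The elements of $\mathcal U$ in the class $C^2$ are the ideals $\mf w=\mf c/\overline{\mf c}$, where $\mf c=[a,\frac12(-b+\sqrt{-D})]$ is the ideal attached to a form $aX^2+bXY+cY^2$ in the class $C$. We have $\hgt(\mf w)=a/\gcd(a,b)$. If the integral ideals in $C$ are parametrised by the vectors $(X,Y)\in\Z^2$ of this form, up to proper automorphisms, then the map $\mf a\mapsto\mf w\overline{\mf a}$ becomes
\begin{equation}\label{refl}
(X,Y)\mapsto(X+bY/a,\,-Y).
\end{equation}
In particular, $\mf w\overline{\mf a}$ is integral if and only if $\hgt(\mf w)\mid Y$.
\end{lemma}

\begin{proof}
Let $\mf w\in\mathcal U$ lie in $C^2$, and take any $\mf c\in C$. Then $\mf w\overline{\mf c}/\mf c$ is generated by an element of norm $1$, which has the form $\alpha/\overline\alpha$ by Hilbert's Theorem 90. Replacing $\mf c$ by a rational multiple of $\alpha\mf c$, we obtain $\mf w=\mf c/\overline{\mf c}$ with $\mf c$ primitive and integral. The converse is clear.

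Write $\omega=\frac12(b+\sqrt{-D})$, so that $\overline{\mf c}=[a,\omega]$ and $\omega^2=b\omega-ac$. Then $a\overline{\mf w}=\overline{\mf c}^2$ is spanned by $a^2$, $a\omega$ and $b\omega-ac$. The largest integer dividing this ideal is $\gcd(a,b)$, which gives the height. The integral ideals in $C$ are $\mf a=\alpha\overline{\mf c}^{-1}$ with $\alpha=aX+\omega Y\ne0$. We have $\mf w\overline{\mf a}=\overline\alpha\,\overline{\mf c}^{-1}$, and \eqref{refl} follows from $\overline\omega=b-\omega$.
\end{proof}

Let $\mathcal X$ consist of the principal elements of $\mathcal U$ other than $\OO$, together with the elements of $\mathcal U$ in $C^2$ other than $\mf w_f$. The next lemma says that these are sparse.

\begin{lemma}\label{sparse}
For $V\ge2$ we have
\[\sum_{\mf w\in\mathcal X,\ \hgt(\mf w)\le V}\frac1{\hgt(\mf w)}\ll\tau(D)\big(D^{-1/4}+D^{-1/2}\log V\big).\]
\end{lemma}

\begin{proof}
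Let $\mf w\ne\mf w'$ be elements of $\mathcal U$ in the same class, with heights $t\ge t'$. Then $tt'\mf w\overline{\mf w'}$ is generated by an element of $\OO\setminus\Z$ of norm $(tt')^2$. Hence $(tt')^2\ge D/4$. It follows that every element of $\mathcal X$ has height at least $(D/4)^{1/4}$.

By dyadic summation it now suffices to show that $C^2$ contains $O(\tau(D)(1+t/\sqrt D))$ elements of $\mathcal U$ of height at most $t$. The principal class is covered by taking $f$ to be the principal form.

By Lemma \ref{reflection}, such an element is determined by a primitive vector $v\in\Z^2$. This vector is the first in a basis in which $f$ has coefficients $a,b,c$ with $a\le\delta t$, where $\delta:=\gcd(a,b)$ divides $D$. Thus $f(v)\le\delta t$ and $\nabla f(v)\equiv0\pmod\delta$. The entries of the matrix of $\nabla f$ have greatest common divisor at most $2$, so the congruence confines $v$ to a lattice of index at least $\delta/2$. The ellipse $f\le\delta t$ has area $2\pi\delta t/\sqrt D$. A centred ellipse contains $O(1+\text{area}/\text{covolume})$ primitive vectors of any lattice. So there are $O(1+t/\sqrt D)$ choices of $v$ for each $\delta\mid D$.
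\end{proof}

We also need the density of the ideals $\mf a$ with $\mf a^*$ integral. These are the ideals contained in $\OO\cap\mf w_f$. The ideal $u\mf w_f$ is primitive of norm $u^2$, so $\OO$ has a basis $e_1,e_2$ with $\mf w_f=[e_1/u,ue_2]$. Therefore $\OO\cap\mf w_f$ has index $u$ in $\OO$. Invertible ideals are locally principal, so $\mf b\cap\mf w_f\mf b$ has index $u$ in $\mf b$ for every $\mf b$. Counting lattice points class by class gives, for fixed $f$,
\begin{equation}\label{first-moment}
\sum_{n\le x}\rho(n)\sim Lx,\qquad\sum_{n\le x}\sum_\GG\rho_\GG(n)\theta_\GG(n)\sim\frac{Lx}u.
\end{equation}

\part{Background material}

\section{Random subset sums}\label{subset}

Erd\H{o}s and Hall \cite{EH} proved a Poisson law for the subset sums of $n$ random elements of an abelian group of order $H$. They assumed that $2^n\asymp H$ and that there are $o(H)$ elements of each fixed order. We need a joint version, with a strong error term and no assumption on the odd torsion. As in Green and Sawhney's treatment of subset sums of integers \cite[Sections 9 and 11]{GS}, we sort $\{0,1\}$-matrices by rank. Here the rank is taken modulo odd primes.

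\begin{proposition}\label{sums}
Let $\Gamma$ be an additive abelian group of order $H$ with $|\Gamma[2]|\le g$. Let $\mbf d_0,\dots,\mbf d_n$ be independent and uniform on $\Gamma$, and put
\[\mbf U(b):=\#\Big\{I\subset\{1,\dots,n\}:\mbf d_0+\sum_{j\in I}\mbf d_j=b\Big\}.\]
Let $\mbf Y(b)$, $b\in\Gamma$, be independent Poisson variables of mean $\mu:=2^n/H$. Then for all $b_1,\dots,b_r\in\Gamma$, not necessarily distinct,
\[\E\prod_{i=1}^r\mbf U(b_i)=\E\prod_{i=1}^r\mbf Y(b_i)+O_r\big(g^{O_r(1)}(1-2^{-r})^n(\mu+\mu^r)\big).\]
\end{proposition}

\begin{proof}
The Poisson moment is $\sum_\pi\mu^{|\pi|}$, summed over the partitions $\pi$ of $\{1,\dots,r\}$ such that $b_i$ is constant on each block. Expand the left side as a sum over tuples $(I_1,\dots,I_r)$, and sort these according to which sets coincide. It then suffices to show, for every $r\ge1$, that
\begin{equation}\label{factorial}
\sum_{I_1,\dots,I_r\text{ distinct}}\PP\Big(\mbf d_0+\sum_{j\in I_i}\mbf d_j=b_i\text{ for all }i\Big)=\mu^r+O_r\big(g^{O_r(1)}(1-2^{-r})^n(\mu+\mu^r)\big).
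\end{equation}

View $(I_1,\dots,I_r)$ as an $r\times n$ matrix with distinct rows. Let $P\subset\{0,1\}^r$ be its set of columns, and let $\Lambda\subset\Z^r$ be the lattice generated by $P$ and $(1,\dots,1)$. The vector formed by the $r$ sums is uniform on the subgroup $\Lambda\Gamma$ of $\Gamma^r$. If $P=\{0,1\}^r$, the probability in \eqref{factorial} is therefore $H^{-r}$. There are $2^{rn}(1+O_r((1-2^{-r})^n))$ such matrices, and they give the main term.

Now fix $P\ne\{0,1\}^r$ arising from a matrix with distinct rows. Let $d$ be the least dimension of the image of $\Lambda$ in $\mathbb F_q^r$, as $q$ runs over the odd primes. Then $1\le d\le r$. We claim that
\begin{equation}\label{two-claims}
|\Lambda\Gamma|\ge g^{-O_r(1)}H^d\qquad\text{and}\qquad|P|\le2^d-1.
\end{equation}
Given this, the matrices with column set $P$ contribute at most $g^{O_r(1)}(2^d-1)^nH^{-d}\le g^{O_r(1)}(1-2^{-r})^n\mu^d$. There are $O_r(1)$ sets $P$, so \eqref{factorial} follows.

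For the first claim, let $e_1,e_2,\dots$ be the nonzero elementary divisors of $\Lambda$. They are $O_r(1)$, and $\Lambda\Gamma\cong\bigoplus_ie_i\Gamma$. Write $\Gamma_q$ for the Sylow $q$-subgroup of $\Gamma$. For odd $q$, at least $d$ of the $e_i$ are prime to $q$, so $\prod_i|e_i\Gamma_q|\ge|\Gamma_q|^d$. For $q=2$, we use the bound $|e_i\Gamma_2|\ge|\Gamma_2|g^{-v_2(e_i)}$ for $d$ values of $i$. Multiplying over $q$ gives the claim.

For the second claim, choose an odd $q$ for which the image $W$ of $\Lambda$ in $\mathbb F_q^r$ has dimension $d$. On $W$, all coordinates are linear forms in some $d$ of them, say $x_1,\dots,x_d$. Hence $|P|\le2^d$. Suppose equality holds. Then each of these linear forms $\sum_jc_jx_j$ maps $\{0,1\}^d$ into $\{0,1\}$. So every $c_j$ is $0$ or $1$, and at most one is $1$ because $q$ is odd. Since $(1,\dots,1)\in W$, exactly one is $1$. Every row of the matrix is therefore a copy of one of the first $d$ rows. The rows are distinct, so $d=r$ and $P=\{0,1\}^r$, a contradiction.
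\end{proof}

We will use the method of moments in a form which allows the mean to tend to $0$ or to $\infty$.

\begin{lemma}\label{mom}
Let $F$ and $\beta$ be as in Theorem \ref{poisson}. Consider a sequence of random variables $\mbf X$ with values in $\Z_{\ge0}$, and a sequence of variables $\mbf Z=\mbf Z(\lambda,\theta)$. Suppose that $\E\mbf X^r=\E\mbf Z^r+o(\lambda+\lambda^r)$ for each fixed integer $r\ge1$. Then $\E F(\mbf X)=\E F(\mbf Z)+o(\psi(\lambda))$.
\end{lemma}

\begin{proof}
Passing to a subsequence, we may assume that $\theta\to\theta_0$ and $\lambda\to\lambda_0\in[0,\infty]$. We show that $\E F(\mbf X)/\psi(\lambda)$ has a limit depending only on $F$, $\lambda_0$ and $\theta_0$. This suffices, since it applies equally with $\mbf X=\mbf Z$. In each case, uniform integrability follows from $F(j)\ll j^\beta$ and the bounds on higher moments.

If $0<\lambda_0<\infty$, then $\mbf X$ converges in law to $\mbf Z(\lambda_0,\theta_0)$, which is determined by its moments. If $\lambda_0=\infty$, then every moment of $\mbf X/\lambda$ tends to $1$. So $\mbf X/\lambda\to1$ in probability, and the limit is $\lim_jF(j)/j^\beta$. If $\lambda_0=0$, then $\E\mbf X^r\sim\lambda(1-\theta_0+2^{r-1}\theta_0)$. The size-biased law $j\PP(\mbf X=j)/\E\mbf X$ then converges, with all its moments, to the law with masses $1-\theta_0$ at $1$ and $\theta_0$ at $2$. The limit is $(1-\theta_0)F(1)+\theta_0F(2)/2$.
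\end{proof}

\section{Mean values of \texorpdfstring{$\rho$}{rho}}\label{means}

In Sections \ref{means}--\ref{compare} we assume that $x\to\infty$ and $D\le\LL^A$, and that $-D$ is fundamental if $\beta>0$. Note that $u\le\sqrt D$ by reduction theory. Each of $L$, $\ell$, $g$ and $\tau(uD)$ is $\LL^{o(1)}$. Also $T=\log(\ell\LL)\sim\log\LL$ and $\kappa=O(1)$.

Set $\nu:=3/2$ if $\beta=0$, and $\nu:=\beta+2$ otherwise. By \eqref{rho-bounds} in the first case and $\rho\le\tau$ in the second, we have uniformly in $p$ that
\begin{equation}\label{local}
\sum_{v\ge0}\rho(p^v)^\nu p^{-7v/8}\ll1.
\end{equation}

We quote the Landau--Selberg--Delange method in the following form, which is a special case of \cite[Theorem 13.2]{Kou}. Let $\alpha$ be multiplicative with $|\alpha|\le\tau_k$, the $k$-fold divisor function. Suppose that for every $J$ we have $\sum_{p\le t}\alpha(p)\log p=zt+O_J(t/(\log t)^J)$ for $t\ge Q$. Then, for $\log X\ge(\log Q)^2$,
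\begin{equation}\label{lsd}
\sum_{n\le X}\alpha(n)=\frac{X(\log X)^{z-1}}{\Gamma(z)}\prod_p\Big(1-\frac1p\Big)^z\sum_{v\ge0}\frac{\alpha(p^v)}{p^v}+O\big(X(\log Q)^{2k}(\log X)^{\Re z-2}\big).
\end{equation}
The implied constant depends only on $k$ and on the constants in the hypothesis.

\begin{lemma}\label{mean}
Uniformly for $-1\le\Re s\le\nu$ and $\sqrt x\le X\le x$ we have
\begin{equation}\label{coprime}
\sum_{n\le X,\ (n,uD)=1}\rho(n)^s=\ell X(\ell\log X)^{z-1}\Big(\frac{E(s)}{\Gamma(z)}+O(\LL^{-2/3})\Big).
\end{equation}
Uniformly for the same $s$ and for bounded functions $a$, we have
\begin{equation}\label{all}
\sum_{n\le x}\sum_\GG\Big(\frac{\rho_\GG(n)}H\Big)^sa(\theta_\GG(n))=Lx\,K(s)\big(B(s;a)+O(\|a\|_\infty\LL^{-1/2})\big).
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{lsd} with $\alpha(n)=\rho(n)^s1_{(n,uD)=1}$, $k=2^{\lceil\nu\rceil}$ and $\log Q=\LL^{1/(8k)}$. For $p\nmid uD$ we have $\alpha(p)=z(1+\chi(p))$, so the hypothesis follows from the Siegel--Walfisz theorem. No prime with $\chi(p)=-1$ divides $u$, since $u$ divides an integer properly represented by $f$. Comparing Euler factors then shows that the product in \eqref{lsd} equals $\ell^zE(s)$. This proves \eqref{coprime}. We note that $1/\Gamma(z)\ll1$ and $E(s)\ll(u/\varphi(u))^{O(1)}\le T^{o(1)}$.

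For \eqref{all}, write $n=mn'$ with $m\mid(uD)^\infty$ and $(n',uD)=1$. The ideals of norm $n'$ lie in one genus, and $\mf w_f$ is trivial at the primes dividing $n'$. Therefore
\[\sum_\GG\rho_\GG(n)^sa(\theta_\GG(n))=\rho(n')^s\sum_\GG\rho_\GG(m)^sa(\theta_\GG(m)).\]
By \eqref{local}, $\sum_{m\mid(uD)^\infty}\rho(m)^\nu m^{-7/8}\le\LL^{o(1)}$. So the terms with $m>\sqrt x$ contribute $O(\|a\|_\infty x^{15/16}\LL^{O(1)})$. For the others we apply \eqref{coprime} with $X=x/m$, and use $(\log X)^{z-1}=\LL^{z-1}(1+O(\LL^{-1}\log m))$.
\end{proof}

Comparing \eqref{all} at $s=1$ with \eqref{first-moment}, for fixed $f$, gives
\begin{equation}\label{B-one}
B(1;1)=1,\qquad B(1;\theta)=1/u.
\end{equation}
For real $\sigma\in[0,\nu]$, the term $m=1$ of \eqref{B-def} shows that
\begin{equation}\label{B-low}
B(\sigma;1)\ge T^{-o(1)}.
\end{equation}
If $-D$ is fundamental, then $\Gamma(z)B(s;1)$ is the product $E(s)$ with the condition $p\nmid u$ removed. In that case $B(\sigma;1)\asymp1$, for every $D$.

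\part{The Poisson law and its consequences}

\section{Evaluating the model}\label{model}

The goal of this section is the following.

\begin{proposition}\label{eval}
$S_\beta$ is asymptotic to the right side of \eqref{low} if $0\le\beta<1$, and to the right side of \eqref{high} if $\beta>1$. Moreover, for every $\beta\ge0$ there is a set $\Sigma\subset[0,\max(1,\beta)]$ of size at most $2$ such that
\begin{equation}\label{crude}
\psi(\lambda)\le\sum_{\sigma\in\Sigma}\lambda^\sigma\quad\text{for all }\lambda,\qquad S_\beta\ge x\LL^{-o(1)}\sum_{\sigma\in\Sigma}K(\sigma).
\end{equation}
\end{proposition}

\subsection{The case $\beta\ge1$}
Take $\Sigma=\{1,\beta\}$. If $\beta=1$ then $S_1\sim Lx/h$ by \eqref{all}. If $\beta>1$, put $\eta:=\frac12\min(1,\beta-1)$. Considering $\lambda\le1$ and $\lambda\ge1$ separately, we have
\[\E\mbf Z(\lambda,\theta)^\beta=(1-\theta+2^{\beta-1}\theta)\lambda+\lambda^\beta+O(\lambda^{1+\eta}+\lambda^{\beta-\eta}).\]
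Apply \eqref{all} to each term, and use \eqref{B-one}. The second derivative of $\log K(\sigma)$ is $\gg T$ on $[1,\beta]$, so $K(1+\eta)$ and $K(\beta-\eta)$ are $o(K(1)+K(\beta))$. This proves Proposition \ref{eval} for $\beta\ge1$. For the rest of the section we assume that $0\le\beta<1$.

\subsection{A Mellin transform}
For $s=\sigma+it$ with $\beta<\sigma<1$, define
\[M(s,\theta):=\int_0^\infty\E\mbf Z(\lambda,\theta)^\beta\lambda^{-s-1}\dd\lambda,\qquad\MM(s):=B(s;M(s,\cdot)),\qquad\NN(s):=\frac{(s-\beta)(1-s)}{1-\beta}\MM(s).\]

\begin{lemma}\label{analytic}
The function $\NN$ is holomorphic on a neighbourhood of the strip $\beta\le\sigma\le1$. In this strip $\NN(s),\NN'(s)\ll T^{o(1)}e^{-|t|}$. We have $\NN(\beta)=B(\beta;1)$ and $\NN(1)=c_\beta$.
\end{lemma}

\begin{proof}
We have $\int_0^\infty(1-e^{-\lambda})\lambda^{-s-1}\dd\lambda=-\Gamma(-s)$ for $0<\sigma<1$. For $\beta=0$ this gives
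\begin{equation}\label{M-zero}
M(s,\theta)=-\Gamma(-s)(1-\theta/2)^s.
\end{equation}
For $\beta>0$ we use $j^\beta=\frac\beta{\Gamma(1-\beta)}\int_0^\infty(1-e^{-jv})v^{-\beta-1}\dd v$ and $\E e^{-v\mbf Z}=e^{-\lambda\phi(v)}$, where
\[\phi(v):=(1-\theta)(1-e^{-v})+\tfrac12\theta(1-e^{-2v}).\]
These give
\[M(s,\theta)=-\Gamma(-s)\frac\beta{\Gamma(1-\beta)}\int_0^\infty\phi(v)^sv^{-\beta-1}\dd v.\]
Now $\phi(v)\asymp\min(v,1)$ and $\phi(v)=v+O(v^2)$. So the last integral is $1/(s-\beta)$ plus a function which is holomorphic and $O(1+|s|)$ for $0<\sigma<2$.

In both cases, $(s-\beta)(1-s)M(s,\theta)/(1-\beta)$ is holomorphic and $O(e^{-|t|})$ in a fixed open strip containing $\beta\le\sigma\le1$. It equals $1$ at $s=\beta$, and $1-\theta+2^{\beta-1}\theta$ at $s=1$. With \eqref{B-one}, this gives the two values of $\NN$.

Let $\eta:=1/\log T$. For $\sigma\le1+\eta$, the bound \eqref{rho-bounds} gives
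\[\sum_{m\mid(uD)^\infty}\frac1m\sum_\GG\rho_\GG(m)^\sigma\le\prod_{p\mid uD}\big(1+O(p^{\eta-1})\big)\ll(\log T)^{O(1)},\]
because $uD$ has $O(T)$ prime factors. Hence $\NN(s)\ll T^{o(1)}e^{-|t|}$ for $\beta-\eta\le\sigma\le1+\eta$. Cauchy's formula gives the bound for $\NN'$.
\end{proof}

\subsection{The periodic function}
For $z_\beta<\kappa<1$, and with $s_j$ as in Section \ref{defs}, define
\begin{equation}\label{Psi-beta}
\Psi_{f,\beta}(\kappa,\xi):=\frac1{\log2}\sum_{j\in\Z}\MM(s_j)e^{-2\pi ij\xi}.
\end{equation}
The coefficients decay exponentially, so this is real-analytic in $\xi$. By \eqref{M-zero} we have $\Psi_{f,0}=\Psi_f$. The next proof expresses $\Psi_f$ as a mixture of translates of one periodic function. The Fourier expansion of a function of this type was computed in \cite[Section 10]{GS}.

\begin{lemma}\label{positive}
Put $\sigma:=\log_22\kappa$ and $d:=\min(\sigma-\beta,1-\sigma)$. Then $\Psi_{f,\beta}(\kappa,\xi)\asymp B(\sigma;1)/d$. The function $\Psi_f(\kappa,\cdot)$ is not constant.
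\end{lemma}

\begin{proof}
Choose a random pair $(m,\GG)$ with $m\mid(uD)^\infty$, with probability proportional to $\rho_\GG(m)^\sigma/m$. Independently, for each prime $p\nmid u$ with $\chi(p)=1$, choose $\mbf v_p\ge0$ with $\PP(\mbf v_p=v)$ proportional to $(v+1)^\sigma p^{-v}$. Put
\[\boldsymbol\theta:=\theta_\GG(m),\qquad\boldsymbol\zeta:=\log_2\rho_\GG(m)+\sum_{p:\,\mbf v_p\ge2}\log_2(\mbf v_p+1).\]
The sum is finite almost surely. Since $z_{s_j}=\kappa$ for every $j$, the definition \eqref{B-def} gives
\begin{equation}\label{mixture}
\MM(s_j)=B(\sigma;1)\,\E\big[M(s_j,\boldsymbol\theta)e^{2\pi ij\boldsymbol\zeta}\big].
\end{equation}
Let $q_\theta(v):=2^{-\sigma v}\E\mbf Z(2^v,\theta)^\beta$. Its Fourier transform at the integer $j$ is $M(s_j,\theta)/\log2$. By Poisson summation,
\[\Psi_{f,\beta}(\kappa,\xi)=B(\sigma;1)\,\E\sum_{k\in\Z}q_{\boldsymbol\theta}(k+\boldsymbol\zeta-\xi).\]
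As $q_\theta(v)\asymp\min(2^{(1-\sigma)v},2^{(\beta-\sigma)v})$, the sum over $k$ is $\asymp1/d$.

Now let $\beta=0$. By \eqref{M-zero} and \eqref{mixture}, the numbers $B_f(s_j)$ are the Fourier coefficients of a nonzero positive measure on $\R/\Z$ carried by a countable set. Such a measure is not a multiple of Lebesgue measure, so $B_f(s_j)\ne0$ for some $j\ne0$. Since $\Gamma$ has no zeros, $\Psi_f(\kappa,\cdot)$ is not constant.
\end{proof}

\subsection{Proof of Proposition \ref{eval} for $\beta<1$}
Let $\sigma$ be the point of $[\beta+1/T,1-1/T]$ nearest to $\log_22\kappa$, and take $\Sigma=\{\sigma\}$. Clearly $\psi(\lambda)\le\lambda^\sigma$. By Mellin inversion and \eqref{all},
\[S_\beta=\frac{Lx}g\big(I+O(T\LL^{-1/2}K(\sigma))\big),\qquad I:=\frac1{2\pi i}\int_{(\sigma)}\MM(s)K(s)\dd s.\]
In each of the three ranges we will find an asymptotic for $I$ of size at least $T^{-1}K(\sigma)$. This makes the error term negligible, and also gives \eqref{crude}.

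Since $|K(\sigma+it)|=K(\sigma)\exp(-z_\sigma T(1-\cos(t\log2)))$, we have
\begin{equation}\label{K-int}
\int_\R\frac{|K(\sigma+it)|}{1+t^2}\dd t\ll T^{-1/2}K(\sigma).
\end{equation}
Put $\lambda_k:=2^k/H$, so that $K(s)=\sum_ke^{-T}(T/2)^k\lambda_k^s/k!$. Mellin inversion for $\psi$ gives
\begin{equation}\label{W}
\frac1{2\pi i}\int_{(\sigma)}\frac{(1-\beta)K(s)}{(s-\beta)(1-s)}\dd s=K(\sigma)\sum_{k\ge0}\PP(\Pois(z_\sigma T)=k)\frac{\psi(\lambda_k)}{\lambda_k^\sigma}=W_++W_-,
\end{equation}
where the terms with $k>\kappa T$ and $k\le\kappa T$ contribute, respectively,
\[W_+:=K(\beta)\PP(\Pois(z_\beta T)>\kappa T),\qquad W_-:=K(1)\PP(\Pois(T)\le\kappa T).\]

\emph{The range $\kappa\le z_\beta+T^{-1/4}$.} Here $\sigma-\beta\ll T^{-1/4}$ and $z_\sigma\ge\kappa$. By Lemma \ref{analytic},
\[\frac{\NN(s)-\NN(\beta)}{(s-\beta)(1-s)}\ll\frac{T^{o(1)}}{1+t^2}\]
on the line of integration. So \eqref{K-int} and \eqref{W} give
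\[I=B(\beta;1)(W_++W_-)+O(T^{-1/2+o(1)}K(\sigma)).\]
Each probability in \eqref{W} is $O(T^{-1/2})$, and summing a geometric series gives $W_-\ll T^{-1/2}K(\sigma)$. For $z_\sigma T<k\le z_\sigma T+T^{1/4}$, the probability is $\gg T^{-1/2}$. For these $k$ we also have $\lambda_k^{\beta-\sigma}\gg1$, because either $\sigma-\beta=1/T$ or $z_\sigma=\kappa$. Hence $W_+\gg T^{-1/4}K(\sigma)$. By \eqref{B-low}, $I\sim B(\beta;1)W_+$.

\emph{The range $\kappa\ge1-T^{-1/4}$.} Here $1-\sigma\ll T^{-1/4}$ and $z_\sigma\le\kappa$. Subtracting $\NN(1)$ in place of $\NN(\beta)$ gives
\[I=c_\beta(W_++W_-)+O(T^{-1/2+o(1)}K(\sigma)).\]
Now $W_+\ll T^{-1/2}K(\sigma)$. For $z_\sigma T-T^{1/4}<k\le z_\sigma T$ we have $\lambda_k^{1-\sigma}\gg1$, because $\kappa=O(1)$ and either $1-\sigma=1/T$ or $z_\sigma=\kappa$. Hence $W_-\gg T^{-1/4}K(\sigma)$. Since $c_\beta\ge\frac12$, we get $I\sim c_\beta W_-$.

\emph{The middle range.} Here $z_\sigma=\kappa$ and $d:=\min(\sigma-\beta,1-\sigma)\gg T^{-1/4}$. Cut the line into the segments $s=s_j+iv/\log2$ with $|v|\le\pi$. On the $j$th segment,
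\[K(s)=K(\sigma)e^{-2\pi ij\log_2H}\exp\big(\kappa T(e^{iv}-1-iv)\big),\]
and by Lemma \ref{analytic}
\[\MM(s)=\MM(s_j)+O(T^{o(1)}d^{-2}e^{-|j|}|v|),\qquad\MM(s_j)\ll T^{o(1)}d^{-1}e^{-|j|}.\]
Laplace's method gives $\frac1{2\pi}\int_{-\pi}^\pi\exp(\kappa T(e^{iv}-1-iv))\dd v=(2\pi\kappa T)^{-1/2}+O(T^{-1})$. Summing over $j$, we obtain
\[I=K(\sigma)\Big(\frac{\Psi_{f,\beta}(\kappa,\log_2H)}{\sqrt{2\pi\kappa T}}+O(T^{-1+o(1)}d^{-2})\Big).\]
By Lemma \ref{positive} and \eqref{B-low}, the relative error is $O(T^{-1/4+o(1)})$. This completes the proof of Proposition \ref{eval}.\qed

\section{Comparison with the model}\label{compare}

In this section we prove Theorem \ref{poisson}. We write $G$ additively and put $\beta':=\max(1,\beta)$, so that $\nu\ge\beta'+\frac12$.

We use Blomer's Siegel--Walfisz theorem for binary quadratic forms \cite{Blomer1}, which is also stated as \cite[Lemma 2]{BF}. In terms of ideals it reads as follows. For each $A'$ there is $c>0$ such that, if $D\le(\log t)^{A'}$, then each class of $G$ contains
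\begin{equation}\label{sw}
h^{-1}\operatorname{li}(t)+O_{A'}\big(te^{-c\sqrt{\log t}}\big)
\end{equation}
integral ideals of prime norm at most $t$.

\subsection{Boxes}
Put $\Delta:=\LL^{-J}$, where $J$ is a large constant. Let $y:=\exp(\LL^\eps)$ and $V:=y^{(\log\LL)^2}$. For $j\ge0$, let $P_j$ be the set of primes $p$ with $\chi(p)=1$ and $y(1+\Delta)^j<p\le y(1+\Delta)^{j+1}$.

For each fixed $\eps>0$ and all large $x$, \eqref{sw} implies the following.
\begin{equation}\label{equi}
\text{Each class contains a proportion }(1+O(\LL^{-2}))/h\text{ of the ideals with norm in }P_j.
\end{equation}
This holds for all $j$, with implied constant $1$. We now let $\eps=\eps(x)$ tend to $0$ so slowly that \eqref{equi} remains true and $\eps\ge(\log\LL)^{-1/2}$. Then $y$ exceeds every fixed power of $\LL$, while $\log V=\LL^{o(1)}$.

From now on $m$ denotes an integer with no prime factor greater than $y$. Using \eqref{local} for $p\mid D$, and $\rho\le\tau$ at the other primes, we have
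\begin{equation}\label{smooth}
\sum_m\rho(m)^\nu m^{-1+1/\log y}\le\LL^{o(1)},\qquad\sum_m\frac1m\le\LL^{o(1)}.
\end{equation}
A \emph{box} is a subset of $[1,x]$ of the form
\[\{mp_1\cdots p_k:p_i\in P_{j_i}\},\]
where $m\le V$, $\rho(m)>0$, $k\ge1$ and $j_1<\dots<j_k$. Distinct boxes are disjoint, and $k\le\LL$.

Suppose that $n\le x$ has $\rho(n)>0$ and lies in no box. Then one of the following holds:
\begin{itemize}
\item $n\le V$, or $n>x(1+\Delta)^{-\LL}$;
\item the part of $n$ composed of primes up to $y$ exceeds $V$;
\item $pp'\mid n$ for some primes with $y<p\le p'\le(1+\Delta)p$.
\end{itemize}
The last case includes all $n$ with a prime factor $p>y$ such that $\chi(p)=-1$. By \eqref{smooth}, the second case occurs for at most $xV^{-1/\log y}\LL^{o(1)}$ integers. Altogether there are $O(x\Delta\LL)$ such $n$.

By \eqref{rho-bounds}, each $n$ contributes $O(\tau(n)^{\beta'})$ to either side of Theorem \ref{poisson}. By Cauchy--Schwarz, the integers outside the boxes contribute $O(x\Delta^{1/2}\LL^{O(1)})$. Since $S_\beta\gg x\LL^{-O(1)}$ by \eqref{crude}, this is $o(S_\beta)$ if $J$ is large enough.

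\subsection{The distribution of $r_f$ on a box}
Fix a box. Choose $n=mp_1\cdots p_k$ uniformly from it, and choose at random one of the two ideals of norm $p_i$. Call its class $\boldsymbol\gamma_i$. For an integral ideal $\mf m$ of norm $m$, write $b_{\mf m}:=C-[\mf m]$. Then
\begin{equation}\label{signed}
r_f(n)=\sum_{\mf m}\#\Big\{e\in\{\pm1\}^k:\sum_ie_i\boldsymbol\gamma_i=b_{\mf m}\Big\}.
\end{equation}
By \eqref{equi}, the law of $(\boldsymbol\gamma_1,\dots,\boldsymbol\gamma_k)$ has density $1+O(1/\LL)$ with respect to the uniform law on $G^k$.

Take the $\boldsymbol\gamma_i$ to be exactly uniform, and condition on $\sum_i\boldsymbol\gamma_i\in C-\GG$ for a genus $\GG$. Let $\mbf X_\GG$ be the right side of \eqref{signed} under this law. Only the ideals $\mf m\in\GG$ contribute to it. The variables
\[\mbf d_0:=\sum_i\boldsymbol\gamma_i,\qquad\mbf d_i:=-2\boldsymbol\gamma_{i+1}\quad(1\le i\le k-1)\]
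are independent. The first is uniform on the coset $C-\GG$, and the others are uniform on $\Gamma:=2G$. The signed sums with $e_1=1$ are the sums $\mbf d_0+\sum_{i\in I}\mbf d_i$, and those with $e_1=-1$ are their negatives. Hence
\[\mbf X_\GG=\sum_{\mf m\in\GG}\big(\mbf U(b_{\mf m})+\mbf U(-b_{\mf m})\big).\]
Here $\mbf U$ is as in Proposition \ref{sums}, translated to the coset $C-\GG$, and $\mu=2^{k-1}/H$. The hypothesis $|\Gamma[2]|\le g$ holds by genus theory.

The average of $F(r_f(n))$ over the box is now
\begin{equation}\label{box-true}
\frac1g\sum_\GG\Big(\E F(\mbf X_\GG)+O\big(\LL^{-1}\E\mbf X_\GG^\beta\big)\Big).
\end{equation}
On the other hand, each element of the box contributes to $S(F)$ the amount
\begin{equation}\label{box-model}
\frac1g\sum_\GG\E F(\mbf Z_\GG),\qquad\mbf Z_\GG:=\mbf Z(\lambda_\GG,\theta_\GG(m)),\quad\lambda_\GG:=2\mu\rho_\GG(m).
\end{equation}

\subsection{Discarding irregular boxes}
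Proposition \ref{sums} gives $\E\mbf U(b)^r\ll g^{O(1)}(\mu+\mu^r)$ for $r=\lceil\beta'\rceil$. It follows that $\E\mbf U(b)^\beta\ll g^{O(1)}\psi(\mu)$: we use $\mbf U^\beta\le\mbf U^r$ if $\mu\le1$, and H\"older's inequality otherwise. Consequently both \eqref{box-true} and \eqref{box-model} are
\[\ll g^{O(1)}\rho(m)^{\beta'}\psi(2^k/H).\]

We sum this over $n'=p_1\cdots p_k\le x/m$, noting that $2^k=\rho(n')$. By \eqref{crude} and \eqref{coprime}, the boxes with a given $m$ contribute to either side
\begin{equation}\label{per-m}
\ll\LL^{\eps_1}S_\beta\,\rho(m)^{\beta'}/m,
\end{equation}
for some $\eps_1=\eps_1(x)\to0$. Increasing $\eps_1$ if necessary, we may assume that $\LL^{\eps_1}\to\infty$ and that both sums in \eqref{smooth} are at most $\LL^{\eps_1}$.

Call a box \emph{regular} if all of the following hold:
\begin{enumerate}
\item[(a)] $\rho(m)\le\LL^{6\eps_1}$;
\item[(b)] $k\ge T/4$;
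\item[(c)] either $D<\LL^{1/10}$, or $m$ is not divisible by the height of any element of $\mathcal X$.
\end{enumerate}
We claim that the other boxes contribute $o(S_\beta)$ to either side.

If (a) fails then $\rho(m)^{\beta'}\le\LL^{-3\eps_1}\rho(m)^\nu$. By \eqref{per-m} and \eqref{smooth}, such boxes contribute $O(\LL^{-\eps_1}S_\beta)$.

If (b) fails, we may insert the factor $2^{T/8}\rho(n')^{-1/2}\ge1$ before applying \eqref{coprime}. For each $\sigma\in\Sigma$ this multiplies the bound by
\[\exp\big(T(\tfrac18\log2-(1-2^{-1/2})z_\sigma)\big)\le e^{-T/20},\]
since $z_\sigma\ge\frac12$. So these boxes contribute at most $\LL^{-1/20+o(1)}S_\beta$.

Finally, suppose that (a) holds and (c) fails. By Lemma \ref{sparse} and \eqref{smooth}, the sum of $1/m$ over the relevant $m\le V$ is at most $\LL^{-1/40+o(1)}$. By \eqref{per-m}, these boxes contribute at most $\LL^{-1/40+o(1)}S_\beta$. This proves the claim.

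\subsection{Regular boxes}
Fix a regular box and a genus $\GG$ with $\rho_\GG(m)\ge1$, and drop the subscript $\GG$ from $\mbf X$, $\mbf Z$ and $\lambda$. With $\mbf Y$ as in Proposition \ref{sums}, put
\[\mbf X':=\sum_{\mf m\in\GG}\big(\mbf Y(b_{\mf m})+\mbf Y(-b_{\mf m})\big).\]
Fix $r\ge1$. By (a) we have $g\rho(m)\le\LL^{o(1)}$, and by (b) the factor $(1-2^{-r})^{k-1}$ is at most a fixed negative power of $\LL$. Also $\mu\le\lambda$. So Proposition \ref{sums} gives
\[\E\mbf X^r=\E(\mbf X')^r+o(\lambda+\lambda^r),\]
uniformly over regular boxes. We claim that $\mbf X'$ may be replaced here by $\mbf Z$.

Suppose first that $D<\LL^{1/10}$. Then $\mu\ge2^{T/4-1}\LL^{-1/10}\to\infty$. The variable $\mbf X'/\lambda$ is an average of variables $\mbf Y(b)/\mu$, so it tends to $1$ in $L^r$ by Minkowski's inequality. The same is true of $\mbf Z/\lambda$, and the claim follows.

Otherwise, (c) says that no element of $\mathcal X$ has height dividing $m$. Let $\mf m,\mf m'$ be integral ideals of norm $m$. Both $\mf m\overline{\mf m'}/m$ and $\mf m\mf m'/m$ lie in $\mathcal U$ and have height dividing $m$. If $b_{\mf m}=b_{\mf m'}$, then the first of these is principal. It therefore equals $\OO$, and $\mf m=\mf m'$. If $b_{\mf m}=-b_{\mf m'}$, then the second lies in the class $2C$. It therefore equals $\mf w_f$, and $\mf m'=\mf m^*$. Conversely, if $\mf m^*$ is integral then it lies in the genus of $\mf m$, and $b_{\mf m^*}=-b_{\mf m}$.

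The set $\mathcal B:=\{b_{\mf m}:\mf m\in\GG\}$ therefore has $\rho_\GG(m)$ elements, and $|\mathcal B\cap-\mathcal B|=\theta_\GG(m)\rho_\GG(m)$. It follows that
\[\mbf X'=\sum_{b\in\mathcal B\,\triangle\,-\mathcal B}\mbf Y(b)+2\sum_{b\in\mathcal B\cap-\mathcal B}\mbf Y(b)\]
has exactly the law of $\mbf Z$. This proves the claim.

Lemma \ref{mom} now gives
\[\E F(\mbf X)=\E F(\mbf Z)+o(\E\mbf Z^\beta),\qquad\E\mbf X^\beta\ll\E\mbf Z^\beta.\]
These estimates are uniform, since the lemma applies along any sequence of regular boxes and genera. Inserting them into \eqref{box-true} and \eqref{box-model}, and summing over the regular boxes, completes the proof of Theorem \ref{poisson}.\qed

\section{Proof of the main theorem}\label{final}

\subsection{Large discriminants}
It remains to treat discriminants beyond a fixed power of $\LL$. For fundamental discriminants the next result is due to Blomer and Granville \cite{BG}; see \cite{Toma} for other discriminants. We include a short proof, which gives the constant in the form we need.

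\begin{proposition}\label{large}
For each $\beta\ge0$ there is $A$ such that, if $D>\LL^A$ and $x/D\to\infty$, then
\[\sum_{n\le x}r_f(n)^\beta\sim c_\beta\frac{\pi x}{\sqrt D}.\]
\end{proposition}

\begin{proof}
Call $n\le x$ \emph{exceptional} if $C$ contains integral ideals $\mf a,\mf a'$ of norm $n$ with $\mf a'\notin\{\mf a,\mf a^*\}$. In that case $\mf w:=\mf a\mf a'/n$ lies in $\mathcal X$ and has height at most $x$, and $\mf a'=\mf w\overline{\mf a}$.

Fix $\mf w$, and use the coordinates of Lemma \ref{reflection}. The vector $(X,Y)$ of $\mf a$ satisfies $\hgt(\mf w)\mid Y$. Since $\mf a'\ne\mf a$, both $Y$ and the integer $W:=2X+bY/a$ are nonzero. Moreover $aW^2/4+DY^2/(4a)=n\le x$. There are therefore at most
\[4\sqrt{x/a}\cdot\frac{4\sqrt{ax/D}}{\hgt(\mf w)}=\frac{16x}{\sqrt D\,\hgt(\mf w)}\]
choices for $(W,Y)$. By Lemma \ref{sparse} there are $O(xD^{-2/3})$ exceptional $n$, provided $A\ge4$. By H\"older's inequality and \eqref{rho-bounds}, the sum of $r_f(n)^{\beta+1}$ over these $n$ is
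\[\ll(xD^{-2/3})^{5/6}\big(x\LL^{O_\beta(1)}\big)^{1/6}=o(x/\sqrt D)\]
if $A$ is large.

Let $r^*(n)$ count the integral ideals $\mf a\in C$ of norm $n$ such that $\mf a^*$ is integral and different from $\mf a$. If $n$ is not exceptional, then $(r_f(n),r^*(n))$ is $(0,0)$, $(1,0)$ or $(2,2)$. In each case
\[r_f(n)^\beta=r_f(n)+(2^{\beta-1}-1)r^*(n).\]
By Lemma \ref{reflection}, $r^*$ counts the vectors of a sublattice of index $u$, up to sign and with two lines removed. Counting lattice points gives
\[\sum_{n\le x}r_f(n)=\frac{\pi x}{\sqrt D}+O(\sqrt x),\qquad\sum_{n\le x}r^*(n)=\frac{\pi x}{u\sqrt D}+O(\sqrt x).\]
Since $\sqrt x=o(x/\sqrt D)$, the result follows.
\end{proof}

\subsection{Conclusion of the argument}

\begin{proof}[Proof of Theorems \ref{main} and \ref{moments}]
Fix a large $A=A(\beta)$. If $D\le\LL^A$, then \eqref{high} and \eqref{low} follow from Theorem \ref{poisson} with $F(j)=j^\beta$, together with Proposition \ref{eval}. This includes the case $\beta=0$ for arbitrary discriminants.

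If $D>\LL^A$, then $H\ge D^{1/3}$ and $T\le3\log\LL$ for large $x$. Hence $\kappa\ge2$ if $A$ is large, and $\PP(\Pois(T)\le\log_2H)\to1$ by Chebyshev's inequality. When $\beta>1$ we also have $K(\beta)=o(K(1))$. Since $LxK(1)/g=Lx/h=\pi x/\sqrt D$, both \eqref{high} and \eqref{low} reduce to Proposition \ref{large}.

To see that \eqref{low} with $\beta=0$ is Theorem \ref{main}, note that
\[B(0;1)=B_f(0),\qquad c_0=1-\frac1{2u},\qquad K(0)=e^{-T/2},\qquad K(\log_22\kappa)=e^{(\kappa-1-\kappa\log2\kappa)T},\]
and that $D\to\infty$ in range (iii). The stated properties of $\Psi_f$ follow from \eqref{Psi-beta} and Lemma \ref{positive}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bg}]
For fundamental discriminants we have $B(\sigma;1)\asymp1$ on $[0,1]$. So $B_f(0)\asymp1$, and Lemma \ref{positive} gives $\Psi_f(\kappa,\xi)\asymp1/((\kappa-\frac12)(1-\kappa))$. This settles range (ii) of Theorem \ref{main}. The probability in (i) is $\asymp1$ when $\kappa\le\frac12$, and the probability in (iii) is $\asymp1$ when $\kappa\ge1$. In the remaining parts of these two ranges, Stirling's formula gives respectively
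\[\PP(\Pois(T/2)>\kappa T)\asymp\frac{e^{(\kappa-1/2-\kappa\log2\kappa)T}}{1+(\kappa-\frac12)\sqrt T},\qquad\PP(\Pois(T)\le\kappa T)\asymp\frac{e^{(\kappa-1-\kappa\log\kappa)T}}{1+(1-\kappa)\sqrt T}.\]
The corollary follows, since $x/\sqrt D\asymp2^{-\kappa T}Lx/g$, and $T=\log(\ell\log x)\sim\log\log x$ when $\kappa\le1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bernays} P.~Bernays, \emph{\"Uber die Darstellung von positiven, ganzen Zahlen durch die primitiven, bin\"aren quadratischen Formen einer nicht-quadratischen Diskriminante}, Dissertation, G\"ottingen, 1912.

\bibitem{Blomer1} V.~Blomer, \emph{Binary quadratic forms with large discriminants and sums of two squareful numbers}, J. Reine Angew. Math. \textbf{569} (2004), 213--234.

\bibitem{Blomer2} V.~Blomer, \emph{Binary quadratic forms with large discriminants and sums of two squareful numbers. II}, J. London Math. Soc. (2) \textbf{71} (2005), 69--84.

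\bibitem{BG} V.~Blomer and A.~Granville, \emph{Estimates for representation numbers of quadratic forms}, Duke Math. J. \textbf{135} (2006), 261--302.

\bibitem{BF} J.~Bourgain and E.~Fuchs, \emph{On representation of integers by binary quadratic forms}, Int. Math. Res. Not. IMRN (2012); arXiv:1105.3698.

\bibitem{Cox} D.~A.~Cox, \emph{Primes of the form $x^2+ny^2$}, 2nd ed., Wiley, 2013.

\bibitem{EH} P.~Erd\H{o}s and R.~R.~Hall, \emph{Some new results in probabilistic group theory}, Comment. Math. Helv. \textbf{53} (1978), 448--457.

\bibitem{GSS} A.~Granville, C.~Sabuncu and A.~Sedunova, \emph{The multiplication table constant and sums of two squares}, Acta Arith. \textbf{214} (2024), 499--522.

\bibitem{GS} B.~Green and M.~Sawhney, \emph{The proportion of permutations fixing a $k$-set}, arXiv:2604.28116.

\bibitem{Kou} D.~Koukoulopoulos, \emph{The distribution of prime numbers}, Graduate Studies in Mathematics \textbf{203}, American Mathematical Society, 2019.

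\bibitem{Landau} E.~Landau, \emph{\"Uber die Einteilung der positiven ganzen Zahlen in vier Klassen nach der Mindestzahl der zu ihrer additiven Zusammensetzung erforderlichen Quadrate}, Arch. Math. Phys. (3) \textbf{13} (1908), 305--312.

\bibitem{Toma} R.~Toma, \emph{Estimates for representation numbers of binary quadratic forms and Apollonian circle packings}, J. Number Theory \textbf{214} (2020).

\end{thebibliography}

\end{document}
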